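\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,hyperref}
\usepackage[centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{hypothesis}{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand\R{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\pp{\boldsymbol{\phi}}
\newcommand\PP{\boldsymbol{\Phi}}
\newcommand\uu{\boldsymbol{u}}
\newcommand\bg{\boldsymbol{g}}
\newcommand\br{\boldsymbol{r}}
\newcommand\KK{\boldsymbol{K}}
\newcommand\EE{\boldsymbol{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cU{\mathcal{U}}
\newcommand\cV{\mathcal{V}}
\newcommand\px{\partial_x}
\newcommand\pt{\partial_t}
\newcommand\ud{\,\textnormal{d}}
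\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\sepa{sep}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}

\title[Capture of slow kink-antikink pairs]{Capture of slow kink-antikink pairs for (1+1)-scalar field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study kink-antikink collisions in (1+1)-scalar field models with an analytic double-well potential. We prove that a pair colliding below a certain positive speed is captured: a fixed amount of energy escapes to spatial infinity, and the kink and the antikink never separate again. No spectral assumption and no Fermi golden rule is required. The theorem covers the $\phi^4$ model, for which capture has been observed numerically since the 1970s.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main result}
We study real-valued solutions of
\begin{equation}\label{eq:phi}
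\partial_{tt}\phi-\partial_{xx}\phi+W'(\phi)=0,\quad (t,x)\in\R\times\R,
\end{equation}
where $W$ is a symmetric double-well potential, normalized so that
\begin{equation}\label{on:W}
\begin{cases}
\mbox{$W\in\mathcal C^\infty(\R)$ is even and nonnegative,}\\
\mbox{$W>0$ on $(-1,1)$, $W(\pm1)=0$, $W''(\pm1)=1$.}
\end{cases}
\end{equation}
The \emph{kink} is the static solution defined by $H'=\sqrt{2W(H)}$, $H(0)=0$, and $-H$ is the \emph{antikink}. For some $k>0$, we have $H(x)=1-ke^{-x}+O(e^{-2x})$ as $x\to+\infty$. We write $\pp=(\phi,\pt\phi)$. The conserved energy and the energy of the kink are
\[
\cE[\pp]=\int e[\pp]\ud x,\quad e[\pp]=\frac12(\pt\phi)^2+\frac12(\px\phi)^2+W(\phi),\qquad M=\int_{-1}^1\sqrt{2W}=\int (H')^2 .
\]
Kink-antikink pairs belong to the affine space $\EE=(1,0)+H^1(\R)\times L^2(\R)$. As in \cite{JL}, we measure how far a state is from a widely separated pair at rest by
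\[
d(\pp)=\inf_{x_1,x_2\in\R}\left\{\|\pt\phi\|_{L^2}^2+\|\phi-1+H(\cdot-x_1)-H(\cdot-x_2)\|_{H^1}^2+e^{-(x_2-x_1)}\right\}.
\]

A collision at speed $v\in[0,1)$ is described by one distinguished solution $\Phi_v$. For $v>0$, Chen and Jendrej \cite{CJ} proved that there is exactly one solution $\Phi_v$ whose difference with
\[
1-H\left(\frac{x-vt}{\sqrt{1-v^2}}\right)+H\left(\frac{x+vt}{\sqrt{1-v^2}}\right)
\]
tends to zero exponentially fast in $H^1\times L^2$ as $t\to-\infty$. By uniqueness, it is even in $x$. For $v=0$, Jendrej, Kowalczyk and Lawrie \cite[Theorem 1]{JKL} proved that, up to translations in $t$ and $x$, there is exactly one solution $\Phi_0$ such that $d(\PP_0(t))\to0$ as $t\to-\infty$. We call it the \emph{threshold pair} and take it even in $x$. In all cases, $\cE[\PP_v]=2M/\sqrt{1-v^2}$.

\smallskip

Kowalczyk and Martel \cite{KM} showed that, under a Fermi golden rule and a spectral condition, a single kink radiates away the energy of a small odd excitation. We ask what radiation does in a collision. For the $\phi^4$ model, simulations \cite{AKL,CSW,Ku,Su} show that the pair bounces back if $v$ exceeds about $0.26$ and is captured if $v$ is below about $0.19$. In between there are \emph{resonance windows}, in which the energy stored in the internal modes is returned to the kinks, and they escape after several bounces.

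Since $\cE[\PP_v]\geq 2M$, the conservation laws never prevent escape. Moreover, the collision is not perturbative, even for small $v$: the kinks lose their identity, and no approximation of the resulting large solution is known for long times. We prove capture under two conditions that can be read off the potential.

\begin{hypothesis}[Analyticity]
The function $W$ is real analytic in a neighborhood of $[-1,1]$.
\end{hypothesis}

\begin{hypothesis}[No accessible third vacuum]
There exists $\phi_*>1$ such that $W>0$ on $(1,\phi_*]$ and
\[
\int_1^{\phi_*}\sqrt{2W}>M.
\]
\end{hypothesis}

Hypothesis 2 holds whenever $\pm1$ are the only zeros of $W$ and $\liminf_{+\infty}W>0$.

\begin{theorem}\label{TH:1}
Let $W$ satisfy \eqref{on:W} and Hypotheses 1 and 2. There exist $v_*>0$ and $c_*>0$ such that, for every $v\in[0,v_*)$, the solution $\phi=\Phi_v$ satisfies
\begin{equation}\label{eq:capture}
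\inf_{x\in\R}\phi(t,x)\geq-1+c_*\quad\mbox{and}\quad\int_{|x|>c_*t}e[\pp(t)]\ud x\geq c_*\quad\mbox{for all large $t$.}
\end{equation}
\end{theorem}

The first inequality says that the vacuum $-1$, which lay between the incoming kinks, never reappears. By conservation of energy, the measure of the set $\{x:\phi(t,x)<0\}$ then stays bounded as $t\to+\infty$, so the pair does not escape. The second inequality identifies the cause.

The result extends to all solutions that start near a pair at rest, without symmetry.

\begin{corollary}\label{CO:1}
Under the same assumptions, for every small $\eta>0$ there exists $\delta>0$ with the following property. If a solution $\pp$ of \eqref{eq:phi} in $\EE$ satisfies $d(\pp(t_1))\leq\delta$ and $d(\pp(t_2))\geq\eta$ for some $t_1<t_2$, then $d(\pp(t))>\delta$ for all $t\geq t_2$, and \eqref{eq:capture} holds.
\end{corollary}

\begin{remark}
The proof is by contradiction and gives no numerical value for $v_*$. It says nothing about resonance windows or fast collisions. We do not show that the captured remnant decays, nor that the escaping energy behaves like a free wave. The asymptotic stability of the $\phi^4$ kink without symmetry, left open in \cite{KM}, is neither used nor proved.
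\end{remark}

\subsection{References}
For the asymptotic stability of one kink, see \cite{KM,KMM,KMMV} and, for moving kinks with an internal mode, \cite{CLY}. Multi-kinks were constructed and classified in one time direction in \cite{CJ,JKL,JL,JL2}. The conjecture that the threshold pair radiates a quantum of energy after its collision is recorded in \cite[Sect.~1.2]{JKL}. The case $v=0$ of Theorem~\ref{TH:1} proves it under Hypotheses 1 and 2, with radiation understood as in \eqref{eq:capture}. Resonance windows are analyzed in finite-dimensional models in \cite{CSW,GH}. We know of no earlier proof of kink-antikink capture for an equation of the form \eqref{eq:phi}.

Slow kink-kink collisions in the $\phi^6$ model, in which the kinks repel each other and stay far apart, are described in \cite{Mo}. Inelasticity results are known for the quartic gKdV equation \cite{MM1,MM2}, the energy-critical wave equation \cite{MM3} and equivariant wave maps \cite{JL0}. The last work relies on a scattering theorem below the two-soliton energy, which is not available for \eqref{eq:phi}. Corollary~\ref{CO:1} is a one-pass theorem in the sense of Nakanishi and Schlag \cite{NS}.

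The idea of obtaining information on a collision from the spatial tail of the solution is due to Martel and Merle \cite{MM2}. The passage from polynomial to exponential decay in Sect.~4 follows the pattern of Froese and Herbst \cite{FH}, and the estimate \eqref{eq:KPV} is a Klein--Gordon version of a lemma of Kenig, Ponce and Vega \cite{KPV}. The penalization in Sect.~3 is borrowed from the theory of viscosity solutions \cite{CIL}, and the energy-momentum functional in Sect.~6 is of the type used in \cite{CJ,JKL}.

\subsection{Applications}

\begin{example}[The $\phi^4$ model]
The potential $W(\phi)=\frac18(\phi^2-1)^2$ satisfies all the assumptions. The other usual normalizations follow by a dilation of $(t,x)$, which preserves speeds. More generally, Theorem~\ref{TH:1} applies to any even nonnegative polynomial with exactly two real zeros, both nondegenerate, whatever the internal modes and resonances of its kink.
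\end{example}

\begin{example}[The $\phi^8$ model]
Let $W$ be the multiple of $(\phi^2-1)^2(\phi^2-m^2)^2$, $m>1$, that satisfies \eqref{on:W}. Hypothesis 2 reads $(m-1)^3(m^2+3m+1)>10m^2-2$, which holds for $m\geq3$.
\end{example}

\begin{example}[The sine-Gordon model]
For $W(\phi)=\pi^{-2}(1+\cos\pi\phi)$, the next vacuum is $3$ and $\int_1^3\sqrt{2W}=M$. The threshold pair is $\Phi_0=1+\frac4\pi\arctan(t/\cosh x)$, and it does not radiate. Hence the strict inequality in Hypothesis 2 is needed.
\end{example}

\subsection{Outline of proof}
Most of the work goes into showing that $\Phi_0$ radiates. Formally, $\Phi_0(t,x)-1\approx a(t)e^{-x}$ for large $x$, with $\ddot a=0$. In the past the kink is located near $x=\log|t|$, so $a$ is negative and of order $|t|$. Then $a$ must be positive and large in the future. In the absence of radiation, this tail persists up to $x\approx\log t$, where it forces $\Phi_0$ to take values forbidden by Hypothesis~2.

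In Sect.~2, we extend the past of $\Phi_0$ to a sector of complex times. In Sect.~3, we prove for general solutions that energy which has left at a positive speed cannot come back. In Sect.~4, we assume that $\Phi_0$ does not radiate and deduce that $\Phi_0-1$ decays almost like $e^{-x}$, with constants that grow subexponentially in time. Sect.~5 makes the formal argument rigorous and reaches a contradiction. In Sect.~6, we show that all solutions close to $\Phi_0$ at one time are captured, and that $\Phi_v$ is such a solution for small $v$. Sect.~7 contains the proof of Corollary~\ref{CO:1}.

\subsection*{Notation}
The letters $C$ and $c$ stand for positive constants that may change from line to line. We write $F\lesssim G$ for $F\leq CG$, and $F\simeq G$ for $F\lesssim G\lesssim F$. The $L^2$ norm is denoted by $\|\cdot\|$, and $\langle f,g\rangle=\int fg$ is bilinear, also for complex functions. We set $\Box=\partial_{tt}-\partial_{xx}$, $\nabla=(\pt,\px)$ and, for $\bg=(g,\pt g)$,
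\[
\|\bg\|_\beta=\|e^{\beta x}g\|_{H^1}+\|e^{\beta x}\pt g\|.
\]
We fix a smooth function $\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,+\infty)$. In terms of $u=\phi-1$, equation \eqref{eq:phi} becomes
\begin{equation}\label{eq:u}
(\Box+1)u=N(u),\quad N(u)=u-W'(1+u)=O(|u|^2).
\end{equation}

\subsubsection*{Energy estimates}
Fix $E_0$ with $2M<E_0<2\int_1^{\phi_*}\sqrt{2W}$. All real solutions below lie in $\EE$ and have energy at most $E_0$. Since $e\geq|\px\phi|\sqrt{2W(\phi)}$, they satisfy
\begin{equation}\label{eq:sup}
\|\phi\|_{L^\infty}\leq\phi_*-c,
\end{equation}
and so they are global. If the energy in an interval $I$ of length at least $1$ is small, it is comparable to $\|\phi\mp1\|_{H^1(I)}^2+\|\pt\phi\|_{L^2(I)}^2$ for one choice of sign. We denote
\[
m(t,x)=\int_x^{+\infty}e[\pp(t)],\qquad \sepa(\phi)=|\{x:\phi(x)<0\}|.
\]
By \emph{finite speed of propagation} we mean that the energy in $(x_1,x_2)$ at time $t$ is at most the energy in $(x_1-|t-t'|,x_2+|t-t'|)$ at time $t'$. In particular, $m(t,x)\leq m(t',x-|t-t'|)$. The following variational fact is standard.

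\begin{lemma}\label{LE:var}
Let $\pp_n\in\EE$ satisfy $\limsup\cE[\pp_n]\leq2M$. If $\limsup_n\inf_x\phi_n\leq-1$, or if $\sepa(\phi_n)\to\infty$, then $d(\pp_n)\to0$.
\end{lemma}
\begin{proof}
The second condition implies the first, since $\int W(\phi_n)$ is bounded. If $x_n$ is a minimum point of $\phi_n$, then
\[
\cE[\pp_n]=\frac12\|\pt\phi_n\|^2+\frac12\big\|\px\phi_n-\sgn(x-x_n)\sqrt{2W(\phi_n)}\big\|^2+2\int_{\phi_n(x_n)}^1\sqrt{2W},
\]
so both norms tend to $0$. Let $x_n^-<x_n<x_n^+$ be zeros of $\phi_n$. Since $\sqrt{2W}$ is locally Lipschitz, Gronwall's lemma gives $|x_n^\pm-x_n|\to\infty$ and $\phi_n(x_n^\pm+\cdot)\to\pm H$ in $H^1_{\rm loc}$. These two profiles exhaust the energy, so away from them $\phi_n$ is close in $H^1$ to the corresponding vacuum.
\end{proof}

\subsubsection*{Static pairs}
Let $\cV\subset\CC$ be a bounded convex open neighborhood of $[-1,1]$ such that $W$ is holomorphic near $\overline\cV$. The function $H$ is real analytic, and $1-H$ is a convergent power series in $e^{-x}$ for large $\re x$. We can thus fix $\vartheta\in(0,\frac\pi8)$ such that $H$ extends holomorphically to $|\im x|\leq3\vartheta$, with the same asymptotics and with values in a compact subset of $\cV$. For $x\in\R$, $|\im y|\leq2\vartheta$ and $\re y$ large, let
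\begin{align*}
K_y&=1-H(x+y)+H(x-y),& Y_y&=\partial_yK_y,\\
R_y&=-\partial_{xx}K_y+W'(K_y),& L_y&=-\partial_{xx}+W''(K_y).
\end{align*}
Then $L_yY_y=\partial_yR_y$, and
\begin{equation}\label{eq:inter}
\begin{gathered}
|R_y|+|\px R_y|+|\partial_yR_y|\lesssim|e^{-2y}|\min\big(1,|e^{y}|e^{-|x|}\big),\\
\langle Y_y,Y_y\rangle=2M+O(|ye^{-2y}|),\quad\langle R_y,Y_y\rangle=4k^2e^{-2y}+O(|e^{-3y}|).
\end{gathered}
\end{equation}
Indeed, with $A=1+H(x-y)$ and $B=1-H(x+y)$, we have
\[
R_y=W'(-1+A+B)-W'(-1+A)-W'(-1+B)=\big(W''(H(x-y))-1\big)B+O(|AB^2|).
\]
In particular $R_y=O(|AB|)$. For the last formula in \eqref{eq:inter}, we use $\langle R_y,Y_y\rangle=-2\langle R_y,H'(\cdot-y)\rangle$, replace $B$ by $ke^{-x-y}$, and observe that $\int e^{-x}(W''(H)-1)H'=\big[e^{-x}(H''+H')\big]_{-\infty}^{+\infty}=-2k$.

\section{Holomorphic extension of the threshold pair}

We begin with the past of $\Phi_0$, where Hypothesis 1 is used. For $\psi>0$, let
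\[
S_\psi=\{-re^{i\psi'}:r\geq0,\ |\psi'|\leq\psi\}.
\]

\begin{proposition}\label{PR:1}
After a time translation, $u=\Phi_0-1$ extends to a neighborhood of $S_\vartheta$ as a holomorphic function of $t$ with values in $H^1$. The extension solves \eqref{eq:u}, the function $1+u$ takes values in $\cV$, and for some $\alpha\in(0,1)$,
\[
\|\uu(t)\|_0+\|\uu(t)\|_\alpha\lesssim1+|t|\quad\mbox{on $S_\vartheta$.}
\]
Moreover, $\Phi_0(t,\log|t|+\cdot)$ converges locally uniformly to a translate of $H$ as $t\to-\infty$.
\end{proposition}

We need a resolvent estimate for $\widetilde L_y=L_y+\langle\cdot,Y_y\rangle Y_y$, acting on even functions. The operator $-\partial_{xx}+W''(H)$ is nonnegative, with kernel spanned by $H'$. Fix $0<c_0<\min(1,2M)$ such that it has no spectrum in $(0,c_0]$.

\begin{lemma}\label{LE:res}
Let $|\im y|\leq2\vartheta$ and $\re y$ be large. For $\zeta$ outside the set $\{|\zeta|>c_0,\ |\arg\zeta|<\vartheta\}$,
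\[
\|(\widetilde L_y-\zeta)^{-1}\|_{L^2\to H^j}\lesssim(1+|\zeta|)^{\frac j2-1},\quad j=0,1.
\]
In particular, for large real $y$ and real even $g$,
\begin{equation}\label{eq:coer}
\|g\|_{H^1}^2\lesssim\langle L_yg,g\rangle+\langle g,Y_y\rangle^2.
\end{equation}
\end{lemma}
\begin{proof}
The operator $\widetilde L_y$ is a uniformly bounded and relatively compact perturbation of $1-\partial_{xx}$. This settles the case of large $|\zeta|$, and for bounded $\zeta$ it reduces the lemma to an a priori estimate. If that estimate fails, there are even functions $f_n$ with $\|f_n\|_{H^1}=1$ and $\|(\widetilde L_{y_n}-\zeta_n)f_n\|\to0$, where $\re y_n\to\infty$, $\im y_n\to\tau$ and $\zeta_n\to\zeta$. Set $H_\tau=H(\cdot-i\tau)$. Any weak limit $f$ of $f_n(\re y_n+\cdot)$ solves
\[
-f''+W''(H_\tau)f+2\langle f,H_\tau'\rangle H_\tau'=\zeta f.
\]
Pairing with $H_\tau'$ gives $(2M-\zeta)\langle f,H'_\tau\rangle=0$, so $\langle f,H'_\tau\rangle=0$. The two Jost solutions of $-f''+W''(H)f=\zeta f$ are holomorphic in the strip, being given by Volterra series along horizontal lines, and their Wronskian is constant. If $f\neq0$, it follows that $\zeta$ is an eigenvalue of $-\partial_{xx}+W''(H)$. Then $\zeta=0$ and $f$ is a multiple of $H_\tau'$, which contradicts $\langle f,H'_\tau\rangle=0$. Hence $f=0$. By evenness, $(\widetilde L_{y_n}-1+\partial_{xx})f_n\to0$ in $L^2$. Thus $(1-\partial_{xx}-\zeta)f_n\to0$, and $f_n\to0$ in $H^1$, a contradiction.

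For real $y$, the operator $\widetilde L_y$ is self-adjoint, so $\widetilde L_y\geq c_0$, and \eqref{eq:coer} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:1}]
We reverse time and construct a solution in $\Sigma=\{t:|\arg(t-T)|<\vartheta\}$, for $T$ large. Let $y_0(t)=\log\big(kt\sqrt{2/M}\big)$, so that $2M\ddot y_0+4k^2e^{-2y_0}=0$ and $|\im y_0|<\vartheta$.

\emph{Step 1: the linear problem.}
Let $X^j$ be the space of even complex functions $f$ with $\cosh(\alpha x)f\in H^j$. Conjugation by $\cosh(\alpha x)$ changes $\widetilde L_y$ by an operator of norm $O(\alpha)$ from $H^1$ to $L^2$, uniformly in $y$. We fix $\alpha\in(0,\frac18]$ so small that Lemma~\ref{LE:res} holds in the spaces $X^j$. Then $\widetilde L_y$ is invertible and sectorial of angle $\vartheta$ on $X^0$. Its square root $A_y$ is holomorphic in $y$, invertible and sectorial of angle $\vartheta/2$ (see \cite[Chapter 3]{Ha}). Moreover, $A_y^{-1}=\frac2\pi\int_0^\infty(\widetilde L_y+r^2)^{-1}\ud r$ is bounded from $X^0$ to $X^1$, as one sees by comparing it with $(1-\partial_{xx})^{-1/2}$ through the resolvent identity. Therefore,
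\begin{equation}\label{eq:semi}
\|e^{\pm izA_y}\|_{X^0\to X^0}+\|A_y^{-1}e^{\pm izA_y}\|_{X^0\to X^1}\lesssim e^{-c|z|}\quad\mbox{for $\arg z=\pm\vartheta$.}
\end{equation}
Write $A(t)$ and $\widetilde L(t)$ for the operators at $y=y_0(t)$. For holomorphic functions on $\Sigma$, we use the norms
\[
[F]_0=\sup_\Sigma|t|^{\frac74}\|F\|_{X^0},\quad[g]_1=\sup_\Sigma|t|^{\frac74}\big(\|g\|_{X^1}+\|\dot g\|_{X^0}\big).
\]
The rays $t+e^{\pm i\vartheta}\R_+$ stay in $\Sigma$, and $|s|\geq|t|$ on them. Define
\[
\cG F(t)=\frac1{2i}\sum_\pm\pm\int_{t+e^{\pm i\vartheta}\R_+}A(s)^{-1}e^{\pm i(s-t)A(s)}F(s)\ud s.
\]
Each integral is holomorphic in $t$, and its derivative can be computed in the direction of its own ray. This gives $\pt\cG F=-\frac12\sum_\pm\int e^{\pm i(s-t)A(s)}F(s)\ud s$, so $[\cG F]_1\lesssim[F]_0$ by \eqref{eq:semi}. Differentiating once more, in $H^{-1}$, we find
\[
\big(\partial_{tt}+\widetilde L(t)\big)\cG F=F+\frac1{2i}\sum_\pm\pm\int\big(\widetilde L(t)-\widetilde L(s)\big)A(s)^{-1}e^{\pm i(s-t)A(s)}F(s)\ud s.
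\]
Since $\|\widetilde L(t)-\widetilde L(s)\|_{X^0\to X^0}\lesssim|t-s|/T$, a Neumann series yields a right inverse of $\partial_{tt}+\widetilde L(t)$, bounded from $[\cdot]_0$ to $[\cdot]_1$ uniformly for large $T$.

\emph{Step 2: the nonlinear problem.}
Let $y=y_0+z$ and $Y=Y_{y(t)}$. The function $K_y+g$ solves \eqref{eq:phi} if $\ddot g+L_yg+Q=0$, where
\[
Q=\ddot yY+\dot y^2\partial_yY_y+R_y+W'(K_y+g)-W'(K_y)-W''(K_y)g.
\]
We first solve the system
\begin{equation}\label{eq:sys}
\ddot g+\widetilde L_yg+Q=0,\qquad\langle Q,Y\rangle=2\langle\dot g,\dot Y\rangle+\langle g,\ddot Y-L_yY\rangle.
\end{equation}
Set $[z]_2=\sup_\Sigma\sum_{j=0}^2|t|^{j+\frac12}|z^{(j)}|$ and suppose that $[g]_1+[z]_2\leq2$. By \eqref{eq:inter}, the system takes the form
\[
\ddot g+\widetilde L(t)g=F,\quad\ddot z-2t^{-2}z=f,\qquad\|F\|_{X^0}\lesssim|t|^{-\frac{15}8}\log|t|,\quad|f|\lesssim|t|^{-\frac{11}4}.
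\]
We invert the first equation by Step 1, and the second one by
\[
z=-\frac{t^2}3\int_{t+\R_+}\frac{f(s)}s\ud s-\frac1{3t}\int_T^ts^2f(s)\ud s,\qquad[z]_2\lesssim\sup_\Sigma|t|^{\frac52}|f|.
\]
This defines a holomorphic map from the ball of radius $2$ into a ball whose radius tends to $0$ as $T\to\infty$. By the Cauchy estimates, it is a contraction of the unit ball for $T$ large. It commutes with complex conjugation, so its fixed point is real for real $t$.

By \eqref{eq:sys}, the function $h=\langle g,Y\rangle$ solves $\ddot h+\langle Y,Y\rangle h=0$. On the real axis, $\langle Y,Y\rangle-2M$ is integrable and $(h,\dot h)\to0$ at $+\infty$. Hence $h\equiv0$, and $K_y+g$ solves \eqref{eq:phi}. Its distance $d$ tends to $0$ as $t\to+\infty$. By the uniqueness theorem of \cite{JKL}, the change of variable $t\mapsto T+1-t$ turns it into a time translate of $\Phi_0$. The remaining assertions follow from the bounds on $z$ and $g$.
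\end{proof}

From now on, the origin of time for $\Phi_0$ is the one given by Proposition~\ref{PR:1}.

\section{Irreversibility of radiation}

The next proposition holds for all solutions of energy at most $E_0$. It states that if some energy is found at distance of order $\lambda$ at one large time $\lambda$, then a fraction of it stays at distance of order $T$ at all later times $T$.

\begin{proposition}\label{PR:2}
There exist $\lambda_0$ and $C$ such that, for any solution, any $w\in(0,\frac12]$, $\lambda\geq\lambda_0$ and $T\geq2\lambda$,
\[
2m(T,wT)\geq w\,m(\lambda,2w\lambda)-C\lambda^{-\frac16}-\frac6\lambda\int_0^\lambda m(0,x)\ud x.
\]
\end{proposition}

By the local conservation of energy and momentum, there is a $\mathcal C^1$ function $U$, unique up to a constant, such that $\px U=-m$ and $\pt U=-\int_x^\infty\pt\phi\,\px\phi$. It satisfies $|\pt U|\leq m$, $\partial_{xx}U=e$ and
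\begin{equation}\label{eq:hess}
(\pt+w\px)^2U=(\px\phi+w\pt\phi)^2+(1-w^2)\cL,\quad\cL=\frac12(\pt\phi)^2-\frac12(\px\phi)^2-W(\phi).
\end{equation}
We show that $U$ is almost convex along timelike lines. The term $\cL$ has no sign, but a maximum principle allows us to evaluate it only at a point where the energy density is small.

\begin{lemma}\label{LE:conv}
Let $\Gamma(t)=x_0+wt$ with $|w|\leq1$, let $f(t)=U(t,\Gamma(t))$ and $0<\mu\leq E_0$. If $\lambda_0$ is large enough, the following holds.

\emph{(i)} Let $I=[t_0,t_0+T]$ with $T\geq\lambda_0$, and let $\bar f$ be the affine function equal to $f$ on $\partial I$. If $m(t,\Gamma(t)-4T^{5/6})\leq\mu$ on $I$, then $f\leq\bar f+C\mu T^{5/6}$ on $I$.

\emph{(ii)} If $\lambda\geq\lambda_0$ and $m(t,\Gamma(t)-64(t+\lambda)^{5/6})\leq\mu$ for all $t\geq0$, then for $T\geq2\lambda$,
\[
\frac{f(T)-f(0)}T\geq\frac{f(\lambda)-f(0)}\lambda-C\mu\lambda^{-\frac16}.
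\]
\end{lemma}
\begin{proof}
(i) Set $D=T^{5/6}$ and $h=T^{1/6}$. The subscript $h$ denotes space-time convolution with $h^{-2}\rho(\cdot/h)$, where $\rho\geq0$ is smooth, supported in $[-1,1]^2$ and of integral $1$. By finite speed of propagation, $|\px U_h|\leq\mu$ and $|U_h-U|\leq2\mu h$ at the points $(t,\Gamma(t)+r)$ with $t\in I$, $|r|\leq2D$. On $I\times[-2D,2D]$, consider
\[
\Theta(t,r)=U_h(t,\Gamma(t)+r)-\frac{\mu r^2}D-\bar f(t)-C_1\mu T^{-\frac76}(t-t_0)(t_0+T-t).
\]
Let $(t_*,r_*)$ be a maximum point and $x_*=\Gamma(t_*)+r_*$. The bound on $\px U_h$ gives $|r_*|\leq D/2$. Comparing the values of $\Theta$ at $r_*$ and at $r_*\pm5h$, we obtain
\[
\int(5h-|x-x_*|)_+\,e_h(t_*,x)\ud x\leq\frac{50\mu h^2}D.
\]
By finite speed of propagation again,
\[
\sup_{|t-t_*|\leq h}\int_{|x-x_*|\leq h}e\leq\inf_{|t-t_*|\leq h}\int_{|x-x_*|\leq3h}e\leq\int_{|x-x_*|\leq4h}e_h(t_*,x)\ud x\leq\frac{50\mu h}D.
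\]
The right-hand side is small. So, for one choice of sign, $u=\phi\mp1$ satisfies $\|u(t)\|^2_{H^1(|x-x_*|\leq h)}\lesssim\mu h/D$ for $|t-t_*|\leq h$. By the equation,
\[
\cL=\frac14\Box(u^2)+\frac12uW'(\phi)-W(\phi)=\frac14\Box(u^2)+O(|u|^3).
\]
Moving the derivatives to the mollifier, we get
\[
|\cL_h(t_*,x_*)|\lesssim\Big(h^{-2}+\sqrt{h/D}\Big)\frac\mu D\lesssim\mu T^{-\frac76}.
\]
For $C_1$ large, \eqref{eq:hess} now gives $\partial_{tt}\Theta(t_*,r_*)>0$. Hence $t_*\in\partial I$, and $\max\Theta\leq\mu(2h+D)$. We conclude by taking $r=0$.

(ii) Choose $t_{-1}=0$ and $\lambda=t_0<\dots<t_n=T$ with $t_{j+1}/t_j\in[2,4]$ for $j\geq0$. Let $p_j$ be the slope of the chord of $f$ over $[t_{j-1},t_j]$. Part (i) on $[t_{j-1},t_{j+1}]$ gives $p_{j+1}\geq p_j-C\mu t_j^{-1/6}$. Thus $p_j\geq p_0-C\mu\lambda^{-1/6}$ for all $j$, and the slope over $[0,T]$ is an average of the $p_j$.
\end{proof}

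\begin{proof}[Proof of Proposition~\ref{PR:2}]
Apply (ii) with $\Gamma(t)=wt$ and $\mu=E_0$. Since $|\frac{\textnormal d}{\textnormal dt}U(t,2t)|\leq3m(t,2t)\leq3m(0,t)$, we have, for $t\in\{\lambda,T\}$,
\[
\left|\frac{f(t)-f(0)}t-\frac1t\int_{wt}^{2t}m(t,x)\ud x\right|\leq\frac3t\int_0^tm(0,x)\ud x\leq\frac3\lambda\int_0^\lambda m(0,x)\ud x.
\]
The result follows because $m$ is nonincreasing in $x$.
\end{proof}

\section{Spatial decay in the absence of radiation}

In this section and the next one, $u=\Phi_0-1$, and $m$ and $U$ refer to $\Phi_0$. Aiming at a contradiction, we assume that
\begin{equation}\label{eq:NR}
\lim_{t\to+\infty}m(t,wt)=0\quad\mbox{for every $w>0$.}
\end{equation}
We turn this qualitative information into the following estimate.

\begin{proposition}\label{PR:3}
Assume \eqref{eq:NR}. For any $\beta\in[0,1)$, there exists $C$ such that
\[
\|\uu(t)\|_\beta\leq C\exp\big(C|t|^{\frac9{10}}\big)\quad\mbox{for all $t\in\R$.}
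\]
\end{proposition}

By conservation of energy, Proposition~\ref{PR:1} and finite speed of propagation,
\begin{equation}\label{eq:ext}
\|\uu(t)\|_0\lesssim1+|t|,\qquad m(t,x)\lesssim e^{-\alpha x}\quad\mbox{for $x\geq2|t|$.}
\end{equation}
In particular, we may take $U(t,x)=\int_x^\infty m(t,x')\ud x'$. The first three lemmas concern the future only.

\begin{lemma}\label{LE:poly}
For all $p\geq0$ and $\varepsilon>0$, there exists $C$ such that $m(t,x)\leq Cx^{-p}$ whenever $t\geq0$ and $x\geq\max(1,\varepsilon t^{7/8})$.
\end{lemma}
\begin{proof}
The statement is trivial for $p=0$. Assume it for some $p$ and all $\varepsilon$. Let $\lambda$ be large and $\Gamma(t)=\varepsilon\lambda^{-1/8}(t+\lambda)$. Then $\Gamma(t)-64(t+\lambda)^{5/6}\geq\frac\varepsilon2(t+\lambda)^{7/8}$, so Lemma~\ref{LE:conv} applies with $\mu=C\lambda^{-7p/8}$. By \eqref{eq:NR}, $f'(t)\to0$ as $t\to+\infty$, and by \eqref{eq:ext}, $f(0)\lesssim\mu$. Letting $T\to\infty$ in (ii) gives $f(\lambda)\lesssim\mu\lambda^{5/6}$, and (i) extends this bound to $[0,\lambda]$. Hence, for $t\in[0,\lambda]$,
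\[
\varepsilon\lambda^{\frac78}\,m(t,3\varepsilon\lambda^{\frac78})\leq U(t,2\varepsilon\lambda^{\frac78})\leq f(t)\lesssim\lambda^{\frac56-\frac{7p}8}.
\]
This is the statement for $p+\frac1{21}$ and $3\varepsilon$.
\end{proof}

\begin{lemma}\label{LE:carl}
For $t\geq0$ and $x>0$,
\[
\|\uu(t)\|_{(H^1\times L^2)(x,+\infty)}\lesssim(1+t)\exp\left(-\frac{c\,x^8}{(t+x)^7}\right).
\]
\end{lemma}
\begin{proof}
Let $\varepsilon\in(0,\frac\alpha4]$ be small, and let $\lambda$ be large depending on $\varepsilon$. Set
\[
s=t+\lambda,\quad\varrho=\lambda^{\frac18}s^{\frac78},\quad n=\varepsilon\lambda,\quad\varphi=n\log\frac x\varrho,\quad\Omega=\{t>0,\ \varrho<x<8s\}.
\]
We claim the Carleman estimate
\begin{equation}\label{eq:carl}
n\iint s^{-2}e^{2\varphi}\big(|\nabla g|^2+g^2\big)\lesssim\iint e^{2\varphi}|(\Box+1)g|^2,\quad g\in\mathcal C_c^\infty(\Omega).
\end{equation}
Let $z=e^\varphi g$, and denote derivatives by subscripts. Then $e^\varphi(\Box+1)g=P_1z-P_2z$, where
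\[
P_1=\Box+1+\varphi_t^2-\varphi_x^2,\quad P_2=2\varphi_t\pt-2\varphi_x\px+\Box\varphi.
\]
Since $\varphi_{tx}=0$, integration by parts gives
\[
-2\iint P_1z\,P_2z=4\iint\big(\varphi_{tt}z_t^2+\varphi_{xx}z_x^2\big)+\iint\big(4\varphi_{tt}\varphi_t^2+4\varphi_{xx}\varphi_x^2-\Box^2\varphi\big)z^2.
\]
Put $\xi=z_x/x$ and $\tau=z_t/s$. Then $\varphi_{tt}z_t^2+\varphi_{xx}z_x^2=n(\frac78\tau^2-\xi^2)$ and, for $n\geq32$,
\[
(P_2z)^2\geq\frac{32}n(P_2z)^2\geq64n\Big(\xi+\frac78\tau\Big)^2-\frac{32}n(\Box\varphi)^2z^2.
\]
The form $16(\xi+\frac78\tau)^2+\frac78\tau^2-\xi^2$ is positive definite. On $\Omega$ we have $\lambda s\leq x^2\leq64s^2$, so $|\nabla\varphi|\lesssim\varepsilon$ and all the coefficients of $z^2$ above are $O(n^3x^{-4})=O(\varepsilon^2ns^{-2})$. Therefore,
\[
\iint(P_1z-P_2z)^2\geq\iint(P_1z)^2+cn\iint s^{-2}|\nabla z|^2-C\varepsilon^2n\iint s^{-2}z^2.
\]
Multiplying $P_1z$ by $s^{-2}z$ and integrating, we also find $\iint s^{-2}z^2\lesssim\iint s^{-2}|\nabla z|^2+\lambda^{-2}\iint(P_1z)^2$. This proves \eqref{eq:carl} for a small $\varepsilon$, which is now fixed.

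By Lemma~\ref{LE:poly}, $m(t,\varrho)$ is bounded by any negative power of $s$, uniformly in $\lambda$. For fixed $\lambda$, the weight $e^\varphi$ grows polynomially in $\Omega$. By truncation and mollification, \eqref{eq:carl} thus applies to
\[
g=\chi(t)\,\chi(x/\varrho-1)\,\chi(8-x/s)\,u.
\]
Since $|N(u)|\lesssim s^{-2}|u|$ in $\Omega$, the nonlinear term is absorbed by the left-hand side. The derivatives of the cutoffs are bounded and supported in two regions. In the first one, $x\leq2\varrho$, so $e^{2\varphi}\leq4^n$ and the contribution is $O(4^n)$. In the second one, $t\leq1$ or $x\geq7s$. There we use $e^\varphi\leq(x/\lambda)^n\leq e^{\varepsilon x}$ and \eqref{eq:ext}, and the contribution is $O(1)$. As $e^{2\varphi}\geq16^n$ for $x\geq4\varrho$, we obtain
\[
\iint_{t\geq1,\ 4\varrho\leq x\leq7s}s^{-2}\big(|\nabla u|^2+u^2\big)\lesssim4^{-n}.
\]
Using finite speed of propagation, and \eqref{eq:ext} for $x\geq7s$, we deduce that for all $t\geq0$,
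\[
m(t,5\varrho(t))\leq\int_{t+1}^{t+2}m(t',4\varrho(t'))\ud t'\lesssim(1+t)^2e^{-c\lambda}.
\]
Given $(t,x)$, take $\lambda=5^{-8}x^8(t+x)^{-7}$, so that $5\varrho(t)\leq x$. If $\lambda$ is large, $m(t,x)$ is small and controls the square of the norm in the statement. Otherwise the lemma follows from \eqref{eq:ext}.
\end{proof}

To improve the rate of decay, we use a Laplace transform in $x$. For $\theta=\theta_1+i\theta_2$ with $0<|\theta_2|<\frac\pi2$, set $\kappa=\cosh\theta$ and $\sigma=\sinh\theta$. Then
\begin{equation}\label{eq:theta}
\re\kappa=\cosh\theta_1\cos\theta_2,\quad\re\sigma=\tanh\theta_1\,\re\kappa,\quad\frac{\re\sigma}{\im\sigma}=\tanh\theta_1\cot\theta_2.
\end{equation}
For $\beta\in(0,1)$, the set $\cD_\beta=\{\theta:\re\kappa<\beta\}$ has two components, exchanged by $\theta\mapsto-\theta$. Each is mapped conformally onto the strip $0<\re\kappa<\beta$. If $(\Box+1)g=F$, we write
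\begin{equation}\label{eq:Z}
\hat g(t,\kappa)=\int e^{\kappa x}g(t,x)\ud x,\quad Z_g(t,\theta)=\pt\hat g+\sigma\hat g,\quad\mbox{so that}\quad\pt Z_g=\sigma Z_g+\hat F.
\end{equation}
In the strip, $|\sigma|\simeq1+|\kappa|$. By the Plancherel theorem, for $0<b<\beta$ and with constants depending only on $\beta$,
\begin{equation}\label{eq:plan}
\|\bg(t)\|_b^2\simeq\sum_\pm\int_{\re\kappa=b}|Z_g(t,\pm\theta)|^2\,|\textnormal d\kappa|.
\end{equation}
In each analytic continuation below, a point of $\cD_\beta$ is joined to the region where $\re\kappa$ is small by increasing $|\theta_2|$ at fixed $\theta_1$. By \eqref{eq:theta}, $\re\kappa$ decreases along this path, and $\arg\sigma$ moves monotonically towards $\pm\frac\pi2$.

\begin{lemma}\label{LE:fut}
If $\beta\in(0,1)$ and $\|\uu(0)\|_\beta<\infty$, then $\|\uu(t)\|_\beta\leq C\exp(Ct^{9/10})$ for $t\geq0$.
\end{lemma}
\begin{proof}
By finite speed of propagation, $\|\uu(t)\|_\beta$ is locally bounded. Let $w\in(0,\frac12)$; the constants below do not depend on $w$. Set $g=\chi(x-wt)u$ and $F=(\Box+1)g$, so that
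\[
|F|\lesssim g^2+(|u|+|\nabla u|)\mathbf 1_{0\leq x-wt\leq1}.
\]
By Lemma~\ref{LE:carl}, for $\delta=cw^8$ with $c$ small,
\begin{equation}\label{eq:start}
\|\bg(t)\|_\delta+\|\uu(t)\|_{(H^1\times L^2)(wt,+\infty)}\lesssim w^{-8}e^{-\delta t}.
\end{equation}
For $b\in(0,\beta]$, let $B(b)=1+\sup_{t\geq0}e^{-bwt}\|\bg(t)\|_b$. We claim that
\begin{equation}\label{eq:KPV}
B(b)\lesssim1+\int_0^\infty\|e^{b(x-wt)}F(t)\|\ud t.
\end{equation}
Assume that the right-hand side is finite. On $\cD_b\cap\{\tanh\theta_1>w\}$, we have
\[
Z_g(0,\theta)=-\int_0^\infty e^{-\sigma s}\hat F(s,\kappa)\ud s.
\]
Indeed, both sides are holomorphic there, and they agree for $\re\kappa<\delta$ by \eqref{eq:Z} and \eqref{eq:start}. We can thus integrate \eqref{eq:Z} from $+\infty$ when $\tanh\theta_1>w$, and from $0$ otherwise. In both cases, on the line $\re\kappa=b'<b$,
\[
e^{-b'wt}|Z_g(t,\theta)|\leq|Z_g(0,\theta)|+\int_0^\infty e^{-b'ws}|\hat F(s,\kappa)|\ud s.
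\]
The claim follows from \eqref{eq:plan} and the Minkowski inequality, letting $b'\uparrow b$.

By the Sobolev embedding, $\|e^{b(x-wt)}g^2\|\lesssim B(2b/3)^{3/2}\|g\|_{L^\infty}^{1/2}$. So \eqref{eq:start} and \eqref{eq:KPV} give
\[
B(b)\leq Cw^{-16}B(2b/3)^{\frac32}\quad\mbox{for $b\leq\beta$,}\qquad B(b)\leq Cw^{-8}\quad\mbox{for $b\leq\delta$.}
\]
We iterate $J$ times, where $J$ is the smallest integer with $(2/3)^J\beta\leq\delta$, and find
\[
\log B(\beta)\lesssim(3/2)^J\log(1/w)\lesssim w^{-9}.
\]
By \eqref{eq:ext}, $\|\uu(t)\|_\beta\lesssim e^{wt}(1+t+B(\beta))$. For large $t$, we choose $w=t^{-1/10}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:3}]
Call $\beta\in(0,1)$ \emph{admissible} if $\|\uu(t)\|_\beta$ has polynomial growth in $S_\psi$ for some $\psi\in(0,\vartheta]$. By Proposition~\ref{PR:1}, $\alpha$ is admissible. By Lemma~\ref{LE:fut}, it suffices to prove that all $\beta<1$ are admissible. We assume that $\beta$ is admissible, fix $\beta_1<\min(2\beta,1)$, and show that every $b<\beta_1$ is admissible.

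Let $G=N(u)$. For $0\leq b\leq\beta_1$, we have $\|e^{bx}G\|\lesssim\|\uu\|_0^2+\|\uu\|_\beta^2$. This grows polynomially in $S_\psi$, and subexponentially on $\R_+$ by Lemma~\ref{LE:fut}. We treat the component $\theta_2>0$ of $\cD_{\beta_1}$, where $0<\arg\sigma<\pi$. The other one is symmetric. For $t\in S_{\psi/2}$, define
\begin{align*}
Z_1(t,\theta)&=e^{i\psi}\int_0^\infty e^{\sigma re^{i\psi}}\hat G(t-re^{i\psi},\kappa)\ud r&&\mbox{if $\arg\sigma>\tfrac\pi2-\psi$,}\\
Z_2(t,\theta)&=\int_0^te^{\sigma(t-s)}\hat G(s,\kappa)\ud s-e^{\sigma t}\int_0^{\infty}e^{-\sigma s}\hat G(s,\kappa)\ud s&&\mbox{if $\arg\sigma<\tfrac\pi2$,}
\end{align*}
where the first integral in $Z_2$ is taken along the segment. These functions are holomorphic in $\theta$. When $\re\kappa<\beta$, both are equal to $Z_u(t,\theta)$, by integration of \eqref{eq:Z}. Hence they agree on their common domain, and together they extend $Z_u(t,\cdot)$ to the whole component.

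Where $\arg\sigma\geq\frac\pi2-\frac\psi2$, we have $\re(\sigma e^{i\psi})\leq-c$ and we use $Z_1$. Elsewhere, we have $\re\sigma\geq c$ and $\re(\sigma t)\leq0$ on $S_{\psi/2}$, and we use $Z_2$. By the Minkowski inequality, the $L^2$ norms of the extension on the lines $\re\kappa=b$ are bounded by a polynomial in $|t|$, uniformly in $b\in(0,\beta_1)$. The Paley--Wiener theorem and \eqref{eq:plan} give the same bound for $\|\uu(t)\|_b$ on $S_{\psi/2}$.
\end{proof}

\section{Radiation of the threshold pair}

We now identify the tail of $u$ and show that it is incompatible with Hypothesis 2.

\begin{proposition}\label{PR:4}
There exists $w>0$ such that the threshold pair satisfies $\limsup_{t\to+\infty}m(t,wt)>0$.
\end{proposition}

We keep the assumption \eqref{eq:NR} and fix $\nu\in(\frac9{10},1)$. Regarding $x$ as the evolution variable, we solve $(\Box+1)g=G$ from $x=+\infty$ by
\[
\cK[G](t,x)=-\frac12\iint_{|\tau|<r}I_0\big(\sqrt{r^2-\tau^2}\big)\,G(t+\tau,x+r)\ud\tau\ud r.
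\]
Here $I_0$ is the modified Bessel function, and $0\leq I_0(r)\leq e^r$. For $0\leq\varepsilon\leq1$,
\begin{equation}\label{eq:K}
|g|\lesssim\min\big(1,e^{-\frac34x+\varepsilon|t|^\nu}\big)\quad\mbox{implies}\quad|\cK[N(g)]|+|\pt\cK[N(g)]|\lesssim e^{-\frac32x+2\varepsilon|t|^\nu}.
\end{equation}
By Proposition~\ref{PR:3}, the function
\[
\ell=u-\cK[N(u)]
\]
is well defined and solves $(\Box+1)\ell=0$ on $\R^2$. For every $\beta<1$, it is $O(e^{-\beta x+2|t|^\nu})$ on $x\geq0$.

\begin{lemma}\label{LE:far}
The function $a(t)=\ell(t,0)$ is entire of exponential type zero. With $\tilde a(\sigma)=\sum_{j\geq0}a^{(j)}(0)\sigma^{-j-1}$, we have on $\R^2$
\begin{equation}\label{eq:far}
\ell(t,x)=\frac1{2\pi i}\oint_{|\sigma|=\frac14}\tilde a(\sigma)\,e^{\sigma t-\sqrt{1+\sigma^2}\,x}\ud\sigma.
\end{equation}
The same holds for any space-time translate of $\ell$.
\end{lemma}
\begin{proof}
For $x\geq0$ and $\pm\re\sigma>0$, let $f(\sigma,x)=\int_0^{\pm\infty}e^{-\sigma t}\ell(t,x)\ud t$. With $\kappa^2=1+\sigma^2$ and $\re\kappa\geq0$,
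\[
-\partial_{xx}f+\kappa^2f=F_\sigma,\quad F_\sigma=\sigma\ell(0,\cdot)+\pt\ell(0,\cdot).
\]
Both $f$ and $F_\sigma$ belong to $e^{-\beta x}L^2(\R_+)$ for all $\beta<1$. When $\re\kappa<1$, this forces
\[
f(\sigma,x)=\int_x^\infty\frac{\sinh\kappa(x-x')}\kappa F_\sigma(x')\ud x'.
\]
This expression is holomorphic in $\sigma$ on the open set $\{\re\kappa<1\}$, which contains $i\R\setminus\{0\}$. It is bounded for $|\re\sigma|\leq\frac12$ and $|\sigma|$ large. Hence $f(\cdot,x)$ extends holomorphically to $\CC\setminus\{0\}$ and is bounded at infinity, where it vanishes. By uniqueness of the Laplace transform, $\ell(t,x)=\frac1{2\pi i}\oint f(\sigma,x)e^{\sigma t}\ud\sigma$ on any circle centered at $0$. Thus $a$ has exponential type zero and $\tilde a=f(\cdot,0)$.

For $|\sigma|<1$, the function $f-\tilde a(\sigma)e^{-\kappa x}$ is the $L^2$ solution of the Dirichlet problem on $\R_+$ with source $F_\sigma$. It is holomorphic at $\sigma=0$ and does not contribute to the integral. This proves \eqref{eq:far} for $x\geq0$. It extends to $\R^2$ by uniqueness for the Cauchy problem in the $x$ direction. The bounds that we used also hold for translates.
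\end{proof}

The next lemma says that, seen from the edge of its tail, $\Phi_0$ looks like a kink or like the vacuum.

\begin{lemma}\label{LE:front}
Suppose that $u_n=u(t_n+\cdot,x_n+\cdot)$ satisfies $|u_n|\leq Ce^{-\frac34x+\varepsilon_n|t|^\nu}$ on $\R^2$, where $\varepsilon_n\to0$. Then, along a subsequence, $\ell(t_n,x_n)$ converges to a limit $b\leq0$, and
\[
\sup_{x\in\R}e^{\frac34x}|u_n(0,x)-q_b(x)|\to0,
\]
where $q_0=0$ and $q_b=H(\cdot-\log(|b|/k))-1$ for $b<0$.
\end{lemma}
\begin{proof}
Let $\ell_n=u_n-\cK[N(u_n)]$ and $a_n=\ell_n(\cdot,0)$. By \eqref{eq:K}, $|a_n(t)|\lesssim e^{2\varepsilon_n|t|^\nu}$ on $\R$. The Phragm\'en--Lindel\"of principle states that a function of exponential type zero in a half-plane is bounded by its supremum on the boundary \cite[Chapter 6]{Bo}. We apply it to $a_n(t)\exp(-C\varepsilon_n(\mp it)^\nu)$ in $\pm\im t\geq0$, and get $|a_n(t)|\lesssim e^{C\varepsilon_n|t|^\nu}$ on $\CC$. By the theorems of Montel and Liouville, a subsequence of $a_n$ converges locally uniformly to a real constant $b$. Since $\tilde a_n(\sigma)=\int_{\bar\sigma\R_+}e^{-\sigma t}a_n(t)\ud t$, we have $\tilde a_n\to b/\sigma$ uniformly on $|\sigma|=\frac14$. By \eqref{eq:far} and \eqref{eq:K}, it follows that $\ell_n\to be^{-x}$ locally uniformly, and
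\begin{equation}\label{eq:78}
|u_n(0,x)|\lesssim e^{-\frac78x}\quad\mbox{for $x\geq0$.}
\end{equation}

By the energy bound, the $u_n$ are bounded and equicontinuous. A subsequence converges locally uniformly to a solution of
\[
u_\infty=be^{-x}+\cK[N(u_\infty)],\quad|u_\infty|\lesssim e^{-\frac34x}.
\]
Let $q$ be the solution of $q''=W'(1+q)$ with $q=be^{-x}+O(e^{-2x})$ at $+\infty$. It satisfies the same integral equation on any half-line $[x_0,+\infty)$ where it is defined. There, $\omega(x)=e^x\sup_t|u_\infty-q|$ is bounded and
\[
\omega(x)\lesssim\int_x^\infty(x'-x)e^{-\frac34x'}\omega(x')\ud x'.
\]
By Gronwall's lemma, $u_\infty=q$. If $b>0$, then $q>0$ and $q'=-\sqrt{2W(1+q)}$. By Hypothesis 2, $1+q$ reaches the value $\phi_*$ at a finite point, which contradicts \eqref{eq:sup}. So $b\leq0$ and $q=q_b$. The weighted convergence follows from \eqref{eq:sup} and \eqref{eq:78}.
\end{proof}

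We also need to know that, at energy exactly $2M$, kinks can separate only logarithmically.

\begin{lemma}\label{LE:log}
For all $t\in\R$, $\sepa(\Phi_0(t))\leq2\log(1+|t|)+C$.
\end{lemma}
\begin{proof}
Fix a small $\eta>0$ and let $\mathcal O=\{t:d(\PP_0(t))<\eta\}$. By Lemma~\ref{LE:var}, $\sepa(\Phi_0(t))$ is bounded outside $\mathcal O$. On $\overline{\mathcal O}$, evenness and the implicit function theorem give $\Phi_0=K_y+g$, where $y$ is large, $g$ is small in $H^1$ and $\langle g,Y_y\rangle=0$. We have $\sepa(\Phi_0)=2y+O(1)$, and differentiating the orthogonality condition gives $|\dot y|\lesssim\|\pt\Phi_0\|$. Since $\partial_y\cE[(K_y,0)]=\langle R_y,Y_y\rangle$, we obtain from \eqref{eq:inter}
\[
2M=\cE[\PP_0]=2M+O(e^{-2y})+\frac12\|\pt\Phi_0\|^2+\langle R_y,g\rangle+\frac12\langle L_yg,g\rangle+O(\|g\|_{H^1}^3).
\]
By \eqref{eq:coer}, $\|\pt\Phi_0\|\lesssim e^{-y}$. Hence $|\frac{\textnormal d}{\textnormal dt}e^y|\lesssim1$ on $\mathcal O$. We integrate from $t$ towards $0$, stopping if we meet $\partial\mathcal O$.
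\end{proof}

\begin{proof}[Proof of Proposition~\ref{PR:4}]
Define $X(t)$ by $e^{\frac34X(t)}=\sup_xe^{\frac34x}|u(t,x)|$. By Proposition~\ref{PR:3}, this supremum is continuous in $t$ and $X(t)\leq C(1+|t|^{9/10})$. We claim that
\begin{equation}\label{eq:X}
X(t)\leq\log(1+|t|)+C.
\end{equation}
Otherwise, $X(s_n)-\log|s_n|\to+\infty$ for some sequence with $|s_n|\to\infty$. Let $\varepsilon_n=|s_n|^{-\nu}$, let $t_n$ be a maximum point of $X(t)-\varepsilon_n|t|^\nu$, and let $x_n=X(t_n)$. Then $x_n\to+\infty$ and $X(t_n+t)\leq x_n+\varepsilon_n|t|^\nu$, so Lemma~\ref{LE:front} applies. Since $\sup_xe^{\frac34x}|u_n(0,x)|=1$, we have $b<0$. Thus $\Phi_0(t_n,x_n+\cdot)$ converges to a kink. By Lemma~\ref{LE:var} and evenness, $\sepa(\Phi_0(t_n))=2x_n+O(1)$. Lemma~\ref{LE:log} now gives
\[
X(s_n)-1\leq x_n-\varepsilon_n|t_n|^\nu\leq\log(1+|t_n|)-|t_n/s_n|^\nu+C\leq\log|s_n|+C.
\]
This contradiction proves \eqref{eq:X}.

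By \eqref{eq:X}, we have $|u|\lesssim(1+|t|)^{3/4}e^{-3x/4}$, and so $|\cK[N(u)]|\lesssim(1+|t|)^{3/2}e^{-3x/2}$. In particular, $a(t)=O(|t|^{3/2})$ at infinity on $\R$. The Phragm\'en--Lindel\"of principle applied to $a(t)/(t\pm i)^2$ shows that $a$ grows at most quadratically on $\CC$, so it is a polynomial. By its growth on $\R$, it has the form $a(t)=a_0+a_1t$, and \eqref{eq:far} gives
\[
\ell(t,x)=(a_0+a_1t)e^{-x}.
\]
By \eqref{eq:X} again, Lemma~\ref{LE:front} applies to both sequences $(t_n,x_n)=(\pm n,\log n)$, with $\varepsilon_n=n^{-\nu}$. The corresponding limits are $b=\pm a_1$, and both are nonpositive. Hence $a_1=0$, and $\Phi_0(-n,\log n+\cdot)\to1$ along a subsequence. This contradicts the last assertion of Proposition~\ref{PR:1}. Therefore, \eqref{eq:NR} is false.
\end{proof}

\section{Conclusion of the proof of Theorem~\ref{TH:1}}

We first combine Propositions~\ref{PR:2} and~\ref{PR:4} to obtain an open set of captured solutions.

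\begin{proposition}\label{PR:5}
There exist $c_*>0$, $T_0>0$ and a neighborhood $\cU$ of $\PP_0(0)$ in $\EE$ such that any solution with $\pp(0)\in\cU$ satisfies, for all $t\geq T_0$,
\[
\int_{x>2c_*t}e\geq c_*,\quad\int_{x<-2c_*t}e\geq c_*,\quad\inf_x\phi(t,x)\geq-1+c_*.
\]
\end{proposition}
\begin{proof}
By Proposition~\ref{PR:4}, we can fix $w$ and $\lambda$ such that the right-hand side of the estimate in Proposition~\ref{PR:2} is positive for $\Phi_0$. This quantity depends continuously on the initial data. So, for data near $\PP_0(0)$ and $t\geq2\lambda$, the energy in $x>wt$ is at least a fixed $c>0$. Since $\Phi_0$ is even, the same is true in $x<-wt$.

If the third inequality failed for every choice of $c_*$, $T_0$ and $\cU$, there would be solutions with $\pp_n(0)\to\PP_0(0)$ and times $T_n\to\infty$ such that $\limsup_n\inf_x\phi_n(T_n)\leq-1$. By Lemma~\ref{LE:var}, $d(\pp_n(T_n))\to0$. Up to $o(1)$, the energy at time $T_n$ is then located within distance $\sqrt{T_n}$ of the kink and the antikink. By the lower bounds just proved, for $n$ large,
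\begin{equation}\label{eq:fast}
\sepa(\phi_n(T_n))\geq wT_n.
\end{equation}

On the other hand, suppose that $\sepa(\phi_n(t))\geq L$, where $L$ and $n$ are large. By Lemma~\ref{LE:var}, $\pp_n(t)$ is close to a widely separated static pair. This pair is an approximate solution, so $\pp_n(t')$ remains close to it for $|t'-t|\leq1$. Thus, for a fixed $L$ and all large $n$, the function $\sepa(\phi_n)$ varies by at most $w/2$ on $[t-1,t+1]$. Going backwards from $T_n$ by unit steps, we obtain
\[
\sepa(\phi_n(T_n))\leq\max\big(L,\sepa(\phi_n(0))\big)+\frac w2(T_n+1).
\]
Since $\sepa(\phi_n(0))\leq\|\phi_n(0)-1\|^2$ is bounded, this contradicts \eqref{eq:fast}.
\end{proof}

This proves Theorem~\ref{TH:1} for $v=0$. The next lemma shows that the orbit of $\PP_v$ meets $\cU$ for all small $v>0$, which completes the proof.

\begin{lemma}\label{LE:slow}
Let $v_n\downarrow0$. Along a subsequence, there are times $t_n$ such that $\PP_{v_n}(t_n)\to\PP_0(0)$ in $\EE$.
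\end{lemma}
\begin{proof}
We reverse time and set $\phi(t)=\Phi_v(-t)$. The constants do not depend on $v$ unless indicated.

\emph{Step 1: modulation.}
For $y$ large and $w>0$ small, let $\gamma=(1-w^2)^{-1/2}$ and
\[
K=K_{\gamma y}(\gamma x),\quad\KK=(K,w\partial_yK),\quad R=R_{\gamma y}(\gamma x),\quad\epsilon=y^2e^{-2y}.
\]
By \eqref{eq:inter}, $\|R\|+\|\partial_yR\|+\|\partial_wR\|\lesssim\epsilon$ and $\langle R,\partial_yK\rangle\simeq e^{-2\gamma y}$. Define
\[
\varpi(\bg,\boldsymbol h)=\langle g_2,h_1\rangle-\langle g_1,h_2\rangle,\quad J\bg=\big(g_2,\partial_{xx}g_1-W''(K)g_1\big),
\]
so that $\varpi(J\bg,\boldsymbol h)=-\varpi(\bg,J\boldsymbol h)$. At the point $\KK$, the vector field of \eqref{eq:phi} equals $w\partial_y\KK-(0,R)$. Differentiating this identity, we get
\begin{equation}\label{eq:JK}
J\partial_y\KK=w\partial_{yy}\KK-(0,\partial_yR),\quad J\partial_w\KK=\partial_y\KK+w\partial_{yw}\KK-(0,\partial_wR).
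\end{equation}
Since $\varpi(\partial_w\KK,\partial_y\KK)$ is close to $2M$, as long as $\pp$ is near the family $\KK$ we can write
\[
\pp=\KK(y(t),w(t))+\bg,\quad\bg=(g_1,g_2),\quad\varpi(\bg,\partial_y\KK)=\varpi(\bg,\partial_w\KK)=0.
\]
As $t\to+\infty$, the quantities $y-vt$, $w-v$ and $|\bg|=\|\bg\|_{H^1\times L^2}$ tend to $0$ exponentially fast. The equation is
\[
\dot\bg=J\bg-(0,Q+R)-\br,
\]
where
\[
Q=W'(K+g_1)-W'(K)-W''(K)g_1,\quad\br=(r_1,r_2)=(\dot y-w)\partial_y\KK+\dot w\,\partial_w\KK.
\]
Let $\mu=|\dot y-w|+|\dot w|$. When we differentiate the orthogonality conditions, the terms linear in $\bg$ cancel up to $O((\epsilon+\mu)|\bg|)$, by \eqref{eq:JK}. We obtain
\begin{equation}\label{eq:mod}
\mu\lesssim\epsilon+|\bg|^2,\qquad\varpi(\partial_w\KK,\partial_y\KK)\,\dot w=-\langle R,\partial_yK\rangle+O(|\bg|^2+\epsilon|\bg|).
\end{equation}

\emph{Step 2: energy estimate.}
Let $\Psi=\chi(x/y)-\chi(-x/y)$ and $\cF=\cF_1+\cF_2$, where
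\begin{align*}
\cF_1&=\int\Big(\frac12g_2^2+\frac12(\px g_1)^2+W(K+g_1)-W(K)-W'(K)g_1+Rg_1\Big),\\
\cF_2&=w\int\Psi g_2\,\px g_1.
\end{align*}
The second orthogonality condition gives $\langle g_1,Y_y\rangle=O(w|\bg|)$. Hence, by \eqref{eq:coer},
\begin{equation}\label{eq:F1}
|\bg|^2\lesssim\cF+C\epsilon^2.
\end{equation}
Using $\dot K=w\partial_yK+r_1$ and integrating by parts, we compute
\begin{align*}
\dot\cF_1&=w\langle Q,\partial_yK\rangle+\langle\dot R,g_1\rangle-\langle R,r_1\rangle-\varpi(\bg,J\br),\\
\dot\cF_2&=w\langle Q,\Psi\px K\rangle+O\big((w/y+\mu)|\bg|^2+w(\epsilon+\mu)|\bg|\big).
\end{align*}
By \eqref{eq:JK} and orthogonality, $|\varpi(\bg,J\br)|\lesssim\mu(w+\epsilon)|\bg|$. Moreover, $|\partial_yK+\Psi\px K|\lesssim e^{-y/2}$. With \eqref{eq:mod} and Young's inequality, this gives
\begin{equation}\label{eq:F2}
|\dot\cF|\lesssim\Big(\frac wy+w|\bg|+|\bg|^2\Big)|\bg|^2+y\epsilon^2.
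\end{equation}

\emph{Step 3: bootstrap.}
Fix $w_*$ small, with $(1-w_*^2)^{-1/2}\leq\frac{17}{16}$, then $y_*$ large, and let $v\leq w_*/2$. Consider the estimates
\begin{equation}\label{eq:boot}
e^{-\frac98y}\leq w\leq w_*,\qquad|\bg|\leq e^{-\frac54y}.
\end{equation}
They hold for large $t$. Indeed, by \eqref{eq:F1} and \eqref{eq:F2}, $|\bg|^2\leq C_v(e^{-3vt}+I)$, where $I(t)=\int_t^\infty s^{-1}|\bg|^2\ud s$. Thus $(t^{C_v}I)'\geq-C_vt^{C_v-1}e^{-3vt}$. Since $t^{C_v}I\to0$, we get $|\bg|^2=O(e^{-3vt})$.

Assume that \eqref{eq:boot} and $y\geq y_*$ hold on $[t,+\infty)$. By \eqref{eq:mod}, $\dot y\simeq w$ and $e^{-17y/8}\lesssim-\dot w\lesssim e^{-2y}$. By \eqref{eq:F2}, $|\dot\cF|\lesssim y^{-1}e^{-5y/2}\dot y$. Integrating from $+\infty$, we find
\begin{equation}\label{eq:impr}
e^{-\frac{17}8y}\lesssim w^2-v^2\lesssim e^{-2y},\qquad|\bg|^2\lesssim y^{-1}e^{-\frac52y}.
\end{equation}
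For $y_*$ large, this strictly improves \eqref{eq:boot}. Since $\dot y\gtrsim e^{-9y/8}$, there is a time $\tau_v$ with $y(\tau_v)=y_*$ such that \eqref{eq:boot} and \eqref{eq:impr} hold on $[\tau_v,+\infty)$.

\emph{Step 4: the limit.}
Take $v=v_n$ and translate time so that $\tau_{v_n}=0$. Along a subsequence, the data converge weakly in $\EE$ and the parameters $(y_n,w_n)$ converge locally uniformly on $\R_+$. By finite speed of propagation and local compactness, the flow is weakly continuous. So the limit is an even solution which stays within $e^{-5y/4}$ of $\KK(y,w)$, where $y(t)\to\infty$ and $w\lesssim e^{-y}$. By \cite{JKL}, it is a time translate of $\Phi_0(-t)$. The energies also converge. By lower semicontinuity, each of the three terms of the energy converges, and thus the convergence is strong in $\EE$. The continuity of the flow completes the proof.
\end{proof}

\section{Proof of Corollary~\ref{CO:1}}

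We use \cite[Theorem 3]{JL}, which for two kinks reads as follows. Let $\eta>0$ be small, and let $\pp_n$ be solutions such that $d(\pp_n(0))=\eta$, $d(\pp_n)\leq\eta$ on $[0,T_n]$ and $d(\pp_n(T_n))\to0$. Then, up to a subsequence and translations in $x$, $\pp_n(0)$ converges in $\EE$ to the initial data of a solution for which $d\to0$ as $t\to+\infty$. (The other case in that theorem, two static kinks at diverging distance, is excluded by $d(\pp_n(0))=\eta$.)

Suppose that the corollary fails for such an $\eta$, and let $\pp_n$, $t_{1,n}$, $t_{2,n}$ be counterexamples with $\delta=\delta_n\to0$. We apply the above result backwards in time, starting from the first time after $t_{1,n}$ at which $d(\pp_n)=\eta$. By the uniqueness of the threshold pair, after extraction and space-time translations, there is $t_0\in\R$ such that $t_{2,n}\geq t_0$ and $\pp_n(t_0)\to\PP_0(t_0)$ in $\EE$.

For $n$ large, we then have $\pp_n(0)\in\cU$. By Proposition~\ref{PR:5}, $\pp_n$ and all its translates satisfy \eqref{eq:capture}. Moreover, $d(\pp_n(t))\geq c$ for $t\geq T_0$, since a small value of $d$ forces $\inf_x\phi_n$ to be close to $-1$. On $[t_0,T_0]$, the functions $d(\pp_n)$ converge uniformly to $d(\PP_0)$, which is continuous and positive. Hence $d(\pp_n(t))>\delta_n$ for all $t\geq t_{2,n}$ when $n$ is large. So $\pp_n$ is not a counterexample, and the corollary is proved.

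\end{document}
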